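\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\sm}{\setminus}

\title[Commutators of diffeomorphisms]{Commutators in the group of diffeomorphisms of a closed manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, on a closed manifold of dimension at least three, every smooth diffeomorphism isotopic to the identity is the commutator of two such diffeomorphisms.
\end{abstract}
\maketitle

\section{Introduction}\label{S: intro}

A \emph{commutator} in a group is an element of the form $kgk^{-1}g^{-1}$. The \emph{commutator width} of a perfect group is the least number of commutators that suffices to express every element as a product. Observe that $f$ is a commutator precisely when $fg$ is conjugate to $g$ for some $g$. Ore \cite{Or} conjectured that non-abelian finite simple groups have commutator width one, and this was confirmed in \cite{LOST}. Here we prove the corresponding statement for diffeomorphism groups.

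Let $M$ be a closed connected smooth manifold of dimension $n$, and let $G$ be the group of $C^\infty$ diffeomorphisms of $M$ that are isotopic to the identity. Thurston \cite{Th} showed that $G$ is simple. Burago, Ivanov and Polterovich \cite{BIP} bounded its commutator width by $4$ for spheres and by $10$ for $3$-manifolds, and Tsuboi \cite{Ts08,Ts12} showed that the width is finite whenever $n\neq2,4$. The best bounds that we know of in the literature are collected by Fukui, Rybicki and Yagasaki \cite{FRY}. They are $4$ if $n$ is odd, $3$ if $n$ is even and $M$ has a handle decomposition without handles of index $n/2$, and $2\nu+7$ if $n\geq6$ is even and $M$ has a triangulation with $\nu$ simplices of dimension $n/2$. These results give no bound for a general $4$-manifold. Whether one commutator is enough is asked for spheres in \cite{BV}, and for the circle in \cite[\S7]{NY}. Our main theorem, deduced in \S\ref{S: main}, determines the width for every $M$ of dimension at least three.

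\begin{theorem}\label{T: main}
If $n\geq3$ then every element of $G$ is a commutator in $G$.
\end{theorem}

The hypothesis on $n$ cannot be dropped, because the width is infinite for orientable surfaces of positive genus \cite{BHW}. We assume from now on that $n\geq3$.

Our starting point is an idea of Gill, O'Farrell and Short \cite[\S4]{GOS}. To write a circle homeomorphism as a composite of three involutions, they multiply it by an auxiliary map, chosen so that the product has just one attracting and one repelling fixed point, and they then build a conjugacy piece by piece. Tsuboi \cite{Ts13} used dynamics of the same kind to show that orientation preserving homeomorphisms of spheres are commutators; see also \cite{BV}. On a general manifold the two fixed points must be replaced by skeleta, and a conjugacy built in this way is seldom smooth along them. We construct such a conjugacy first, and then we repair it.

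Some notation is needed to state these two steps. For $V\subset M$, let $G(V)$ consist of the time-one maps of isotopies with compact support in the interior of $V$. Let $d=\lfloor(n-1)/2\rfloor$, so that $d\geq1$ and $2d<n$. Fix a self-indexing Morse function $\ell$ with a single minimum $p$ and a single maximum $q$, and let $\varphi_t$ be the descending gradient-like flow specified in \S\ref{S: prelim}. Let $A^+$ and $P$ be the unions of the unstable manifolds of the critical points of index at most $d$ and at most $n-d-1$, respectively. Let $A^-$ and $Q$ be the unions of the stable manifolds of the critical points of index at least $n-d$ and at least $d+1$, respectively. The set $A=A^+\cup A^-$ is compact and has dimension at most $d$. If $n$ is odd then $P=A^+$ and $Q=A^-$.

Given disjoint compact neighbourhoods $U^+\subset M\sm Q$ of $A^+$ and $U^-\subset M\sm P$ of $A^-$, we put $U=U^+\cup U^-$. For $g\in G$ we write $\Omega_g$ for the set of points whose $g$-orbit meets both $U^+$ and $U^-$. We call $(g,h)\in G\times G$ a \emph{separated pair} if $U^\pm$ can be chosen so that the following hold.
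\begin{enumerate}
\item[(S1)] The maps $g^{\pm1}$ and $h^{\pm1}$ send $U^\pm$ into its interior, and $g^{\pm1}=\varphi_{\pm\tau}$ on $U^\pm$ for some $\tau>0$.
\item[(S2)] We have $khk^{-1}\in gG(U)$ for some $k$ that is isotopic to the identity through diffeomorphisms preserving $U^+$ and $U^-$.
\item[(S3)] The set $\Omega_h$ contains $A$, and its complement has zero $(n-d)$-dimensional Hausdorff measure.
\item[(S4)] The map $h$ has an attracting fixed point in $\Omega_g$, and $p$ and $q$ lie on different $h$-orbits.
\end{enumerate}
The first step is carried out in \S\ref{S: pair}.

\begin{theorem}\label{T: pair}
Each non-trivial element of $G$ is conjugate to $hg^{-1}$ for some separated pair $(g,h)$.
\end{theorem}

Multiplying $g$ and $h$ on the right by a common factor does not change $hg^{-1}$. The second step, carried out in \S\ref{S: repair}, uses this freedom to remove the error in (S2).

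\begin{theorem}\label{T: repair}
If $(g,h)$ is a separated pair then $g\alpha$ and $h\alpha$ are conjugate in $G$ for some $\alpha\in G$.
\end{theorem}

The paper is arranged as follows. Section~\ref{S: prelim} collects standard material. The new arguments occupy \S\ref{S: pair} and \S\ref{S: repair}, which can be read independently of one another, and \S\ref{S: main} combines them.

\section{Conjugacy and general position}\label{S: prelim}

We use the transversality, isotopy extension and disc theorems freely; see \cite{Hi}. The next statement combines the fragmentation lemma with Thurston's perfectness theorem \cite{Ba,Th}.

\begin{theorem}\label{T: perfect}
Given an open cover of an open set $V$ by subsets of $V$, each element of $G(V)$ is a product of commutators, each formed from two elements of $G(V')$ for some member $V'$ of the cover.
\end{theorem}

If $\psi$ is an embedding defined near the support of $\beta$, then $\psi_*\beta$ denotes $\psi\beta\psi^{-1}$, extended by the identity. Write $\sim$ for conjugacy in $G$. Permuting factors cyclically gives
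\begin{equation}\label{E: slide}
g\beta_1\beta_2\sim g\beta_2(g_*\beta_1),\qquad g\beta_1\beta_2\sim g(g^{-1}_*\beta_2)\beta_1 .
\end{equation}
We say that a left factor \emph{slides forwards} and a right factor \emph{slides backwards}. In particular, a factor can slide any distance in either direction, provided that its support stays disjoint from those of the other factors. Also, if the sets $g^j(B)$, for $-m-1\leq j\leq m$, are disjoint and $\xi\in G(B)$, then
\begin{equation}\label{E: telescope}
\eta g\eta^{-1}=g\,(g^{-m-1}_*\xi)(g^m_*\xi^{-1}),\qquad\text{where }\eta=\prod_{|j|\leq m}g^j_*\xi .
\end{equation}
Identities of this kind underlie Mather's rolling-up construction \cite{Ma}.

Call a set \emph{null} if it has zero $(n-d)$-dimensional Hausdorff measure, and \emph{thin} if it lies in a countable union of submanifolds of dimension at most $d$. Thin sets are null.

\begin{lemma}\label{L: general}
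Let $Y$ be thin, let $B$ be null, and let $h\in G$. Let $\eta_\sigma$ be a smooth family of maps from a neighbourhood of $Y$ to $M$, where $\sigma$ ranges over an open subset of $\mathbb{R}^m$. For almost every $\sigma$,
\begin{enumerate}
\item[(i)] $\eta_\sigma(y)\notin B$ for each $y\in Y$ such that $\sigma\mapsto\eta_\sigma(y)$ is a submersion;
\item[(ii)] $\eta_\sigma(y')\neq h\eta_\sigma(y)$ for all $y,y'\in Y$ such that $\sigma\mapsto(\eta_\sigma(y),\eta_\sigma(y'))$ is a submersion.
\end{enumerate}
\end{lemma}
\begin{proof}
Over a submanifold of dimension $i\leq d$, the pairs $(\sigma,y)$ that violate (i) lie locally in a copy of $B\times\mathbb{R}^{m+i-n}$. This has zero $m$-dimensional measure, and hence so has its projection to $\mathbb{R}^m$. Part (ii) is transversality, since $2d<n$.
\end{proof}

By Baire's theorem, countably many conclusions of this kind can be achieved by one arbitrarily small perturbation, which we call \emph{generic}. Applying (i) to curves shows that the complement of a closed null set is connected, and is non-orientable if $M$ is. To recognise null sets we use the theorem of Douady and Oesterl\'e \cite{DO}; see \cite{NR} for manifolds.

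\begin{theorem}\label{T: DO}
Let $h$ be a diffeomorphism of a Riemannian manifold, and let $K$ be a compact set with $h(K)=K$. If the exterior power $\Lambda^rDh$ has norm less than $1$ at each point of $K$, then $K$ has Hausdorff dimension less than $r$.
\end{theorem}

We next specify the flow. Near a critical point of index $i$, take Morse coordinates $(x,y)\in\mathbb{R}^i\times\mathbb{R}^{n-i}$. We require the generator of $\varphi_t$ to be $(x,-ny)$ there if $i\leq d$, to be $(nx,-y)$ if $i\geq n-d$, and to be $(x,-y)$ if $i=n/2$. As $t\to+\infty$, compact subsets of $M\sm Q$ and $M\sm A^-$ flow uniformly towards $A^+$ and $P$, respectively. As $t\to-\infty$, compact subsets of $M\sm P$ and $M\sm A^+$ flow uniformly towards $A^-$ and $Q$. Moreover, for compact sets $K^+\subset M\sm Q$ and $K^-\subset M\sm P$,
\begin{equation}\label{E: volume}
\sup\nolimits_{K^\pm}\|\Lambda^{d+1}D\varphi_{\pm t}\|\to0\quad\text{as }t\to+\infty .
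\end{equation}
Indeed, forward orbits from $K^+$ spend all but a bounded time in the charts of index at most $d$, where $(d+1)$-vectors contract at exponential rate at least $n-d$. The case of $K^-$ is symmetric.

Put $P^\circ=P\sm A^+$ and $Q^\circ=Q\sm A^-$. Using the flow, extend the charts of index $n/2$ to disjoint invariant charts $\{|x||y|<\epsilon_0\}$. In these charts $P^\circ=\{y=0\}$, $Q^\circ=\{x=0\}$ and $\varphi_t(x,y)=(e^tx,e^{-t}y)$.

Call $\theta\in G$ \emph{admissible} if $\theta(A^+)\cap Q=\theta(P)\cap A^-=\emptyset$. Call it \emph{transverse} if, in addition, $\theta(P^\circ)$ is transverse to $Q^\circ$, in which case $\theta(P)\cap Q$ is finite. The transverse maps form a dense open set containing the identity. We apply the same adjectives to smooth paths of such maps.

Finally we recall \emph{finger moves}. Consider one of the pairs $(\theta(A^+),Q)$ and $(\theta(P),A^-)$ or, for even $n$, the pair $(\theta(P),Q)$. Join a top-dimensional cell of the first member to one of the second by a framed arc that is otherwise disjoint from both. Push a small disc of the first cell along the arc and past its end. This replaces $\theta$ by $\gamma\theta$, where $\gamma\in G(V)$ and $V$ is any prescribed neighbourhood of the arc. For the first two pairs the dimensions sum to $n-1$, and the move is a \emph{crossing change}. For the third pair it is a \emph{birth} of two intersection points.

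In the local model of a birth, the fixed cell is $\{u=w=0\}$ and the moving cell is $\{v=0,\ w=1+s^2-t\zeta(u,s)\}$, for $0\leq t\leq1$. Here $s$ and $w$ are real, and $\zeta$ is a radial bump function of height $2$ with arbitrarily small support. The model of a crossing change omits $s$. The following consequences of general position are standard; compare \cite[Chapter~1]{FQ} for births and \cite{BIP,Ts08} for crossing changes.
\begin{enumerate}
\item[(F1)] A generic path between transverse maps decomposes into admissible paths and finitely many crossing changes. A generic admissible path decomposes into transverse paths and finitely many births and reversed births.
\item[(F2)] The arc of a crossing change can be carried along an admissible path, or isotoped with its ends sliding in their cells, and the outcome changes only by an admissible path. The same holds for births and transverse paths.
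\end{enumerate}

\section{Proof of Theorem~\ref{T: pair}}\label{S: pair}

We first find a copy of $P$ that lies in the same position relative to $Q$ as its image under $f$. We do not try to make this position simple. Intersection points are created but never cancelled, so the Whitney trick is not needed, and dimension four is no exception.

\begin{lemma}\label{L: position}
Suppose that $f^{\pm1}(z)\notin Q$ for each critical point $z\in Q$. Then there is a transverse map $\theta$, joined to the identity by an admissible path and to $f\theta$ by a transverse path, such that
\begin{equation}\label{E: triple}
\theta(P)\cap Q\cap f^{-1}(Q)=\emptyset .
\end{equation}
\end{lemma}
\begin{proof}
Start with $\theta$ close to the identity, such that $\theta$ and $f\theta$ are transverse. Since $P\cap Q$ consists of critical points, \eqref{E: triple} holds.

We claim that any finger move on one of $\theta$ and $f\theta$ can be made while changing the other only by a transverse path. Consider a move on $\theta$. Slide the end of its arc close to the critical point of its cell, so that it lies off $f^{-1}(Q)$. Slide the initial point off the finite set $\theta(P)\cap f^{-1}(Q)$. As $Q$ has codimension at least $d+1\geq2$, the whole arc can now be perturbed to miss $f^{-1}(Q)$. The move then replaces $\theta$ by $\gamma\theta$ with $\gamma\in G(M\sm f^{-1}(Q))$, and it replaces $f\theta$ by $(f_*\gamma)f\theta$ with $f_*\gamma\in G(M\sm Q)$. For a move on $f\theta$ we avoid $f(Q)$ instead, and $\theta$ changes by an element of $G(M\sm Q)$. This proves the claim. In both cases \eqref{E: triple} is preserved. After a crossing change we restore transversality by a small perturbation.

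By (F1) and the claim, we can make crossing changes on $f\theta$ until it, like $\theta$, is joined to the identity by an admissible path. If $n$ is odd then we are done.

If $n$ is even then the components of $\theta$ and $f\theta$ in the space of transverse maps are now related by a chain of births and reversed births. Two births from one component can be made along disjoint arcs, because $n\geq3$. Making both gives a component that is one birth away from each outcome. By induction on the length of the chain, some component can be reached from both $\theta$ and $f\theta$ by births alone. Use the claim to make these births, first on $\theta$ and then on $f\theta$. Births are admissible paths, so the resulting $\theta$ has all the stated properties.
\end{proof}

Let $S_Q$ be the group of time-one maps of isotopies $a_t$ that are the identity near $A^-$ and have the form $(x,y)\mapsto(x,u_t(y))$ near $Q^\circ$. Let $S_P$ be the corresponding group for isotopies $b_t$ that are the identity near $A^+$ and have the form $(x,y)\mapsto(v_t(x),y)$ near $P^\circ$. The neighbourhoods are independent of $t$, so $u_t$ and $v_t$ have compact support. Note that $Q$ has arbitrarily small $a_t$-invariant neighbourhoods, and similarly for $P$ and $b_t$. Note also that $G(M\sm Q)\subset S_Q$ and $G(M\sm P)\subset S_P$.

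\begin{lemma}\label{L: factor}
Suppose that a transverse path $\theta_t$ joins $\theta$ to $F$, and let $D$ be an open neighbourhood of $P\cap\theta^{-1}(Q)$. Then $F=a\theta\gamma b$ for some $a\in S_Q$, $b\in S_P$ and $\gamma\in G(D)$.
\end{lemma}
\begin{proof}
The finite sets $\theta_t(P)\cap Q$ and $P\cap\theta_t^{-1}(Q)$ move by isotopies in $Q^\circ$ and $P^\circ$. Composing $\theta_t$ with paths in $S_Q$ and $S_P$, we may assume that both are stationary.

Split the velocity field of $\theta_t$ as $Y_t+Y_t'$, where $Y_t$ is tangent to $Q$ and vanishes near $Q\sm\theta(D)$, and $Y'_t$ is tangent to $\theta_t(P)$ and vanishes near $\theta_t(P\sm D)$. Such a splitting exists near an intersection point, by transversality. Near any other point one summand can be taken to be zero. A partition of unity on $M\times[0,1]$ gives a global splitting.

Let $a_t$ be the flow of $Y_t$, and define $b_t$ by $\theta_t=a_t\theta b_t$. Then $b_t^{-1}$ is the flow of $-\theta_t^*Y'_t$. Cutting off $Y_t$ gives an isotopy supported in $\theta(D)$ that agrees with $a_t$ near $Q$. Hence $a_1\in G(M\sm Q)\,G(\theta(D))$, and likewise $b_1\in G(D)\,G(M\sm P)$. The lemma follows.
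\end{proof}

The next factorisation plays the part that the Gauss decomposition plays in the work of Ellers and Gordeev \cite{EG} on Ore's conjecture. Let $Z$ be the set of critical points in $A$.

\begin{lemma}\label{L: normal}
Each non-trivial element of $G$ has a conjugate $f$ such that $f\theta=a\theta b$, where $a\in S_Q$, $b\in S_P$, and
\begin{enumerate}
\item[(i)] $\theta$ is transverse, is the identity near $A$, and satisfies \eqref{E: triple};
\item[(ii)] the sets $f^{\pm1}(Z)$ miss $\theta(P)\cup Q$, and $\varphi_t(f(p))\to p$ as $t\to+\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $f(z)\neq z$, then conjugating $f$ by a generic small diffeomorphism moves $f^{\pm1}(z)$ off any given closed nowhere dense set. So, having conjugated $f$ to move every critical point, we can arrange the hypothesis of Lemma~\ref{L: position} and obtain $\theta$.

The complement of $Q\cup f^{-1}(Q)$ is connected and dense, and contains $\theta(A^+)$. Following $\theta$ by an isotopy supported there, we may assume that $f$ moves each point of $\theta(Z\cap A^+)$. Apply isotopy extension to an admissible path from the identity to $\theta$. This gives $a_0\in G(M\sm Q)$ and $b_0\in G(M\sm P)$ such that $a_0\theta b_0$ is the identity near $A$. Replace $\theta$ by $a_0\theta b_0$ and $f$ by $a_0fa_0^{-1}$. The conclusions of Lemma~\ref{L: position} still hold, and $f$ now moves each point of $Z$. Those conclusions are open conditions on $f$, and the basin of $p$ is open and dense, so a further small conjugation gives (ii).

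Put $F=f\theta$, and choose a neighbourhood $D$ of $P\cap\theta^{-1}(Q)$ so small that
\begin{equation}\label{E: D}
D\ \text{ misses }\ A,\quad F^{-1}(Q)\quad\text{and}\quad\theta^{-1}f^{\pm1}(Z).
\end{equation}
Lemma~\ref{L: factor} gives $F=a\theta\gamma b$. Then $f\theta\gamma=(F_*\gamma)a\,\theta\gamma\,b$ and $F_*\gamma\in G(M\sm Q)$. It remains to replace $\theta$ by $\theta\gamma$, which is transverse because $F$ is.
\end{proof}

\begin{lemma}\label{L: model}
For $f$ as in Lemma~\ref{L: normal} there are maps $g$ and $h=fg$, and sets $U^\pm$, such that \textup{(S1)}, \textup{(S2)} and \textup{(S4)} hold, $M\sm\Omega_h$ is null, and $Z\subset\Omega_h$. Conditions \textup{(S1)} and \textup{(S4)} persist under small perturbations of $h$.
\end{lemma}
\begin{proof}
Put $F=f\theta$, $\varphi=\varphi_\tau$ and $\lambda=e^\tau$, where $\tau$ will be large. By \emph{fixed} we mean independent of $\tau$. Let $D$ be a fixed union of small disjoint closed coordinate boxes, centred at the points of $P\cap\theta^{-1}(Q)$, that satisfies \eqref{E: D}. For odd $n$ this set is empty.

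\emph{Construction of $g$.} Let $\tilde a=\varphi a\varphi^{-1}$ and $\tilde b=\varphi^{-1}b\varphi$. As $\tau\to\infty$, the supports of the corresponding isotopies shrink towards $P$ and $Q$, respectively. For large $\tau$, on fixed boxes about compact parts of $P^\circ$ and $Q^\circ$ respectively, these isotopies are
\[
(x,y)\mapsto(x,\lambda^{-1}u_t(\lambda y))\quad\text{and}\quad(x,y)\mapsto(\lambda^{-1}v_t(\lambda x),y).
\]
Near $P$ the map $b$ acts on $x$ alone in such boxes and is the identity outside them. Therefore $\tilde a$ commutes with $b$.

In the first formula, replace $t$ by a cut-off function of $x$ that equals $1$ near the centres of the boxes of $D$. This defines $\tilde a_2\in G(D)$. Write $\tilde a=\tilde a_2\tilde a_1$. Then $\tilde a_1$ has an isotopy whose support shrinks towards a fixed compact subset of $P\sm\theta^{-1}(Q)$. In the same way $\tilde b=\tilde b_1\tilde b_2$, where $\tilde b_2\in G(\theta(D))$ and $\tilde b_1$ has an isotopy whose support shrinks towards a fixed compact subset of $Q\sm\theta(P)$. Define
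\[
\tilde\theta=\tilde b_2\theta\tilde a_2,\qquad g=\tilde\theta\varphi,\qquad h=fg .
\]
Then $\tilde\theta\in\theta G(D)$, so $h=cF\varphi$ with $c\in G(F(D))$. Also $\tilde\theta\to\theta$ uniformly as $\tau\to\infty$. Hence, for large $\tau$,
\[
e^+=\tilde\theta\tilde a_1\tilde\theta^{-1}\in G(K^+)\quad\text{and}\quad e^-=\tilde\theta^{-1}\tilde b_1\tilde\theta\in G(K^-),
\]
where $K^+\subset M\sm Q$ and $K^-\subset M\sm P$ are fixed compact sets.

We are free to enlarge $K^\pm$. We take $K^+$ to be $a_t$-invariant, with $A^+$, $F(A^+)$, $F(D)$ and $f(Z)$ in its interior. We take $K^-$ to be $b_t$-invariant, with $A^-$, $F^{-1}(A^-)$ and $\theta^{-1}f^{\pm1}(Z)$ in its interior. Since $F$ is transverse, each point of $F(P)\cap Q$ is the centre of a small ball on which $w\mapsto(x(w),y(F^{-1}w))$ is a bi-Lipschitz chart. We take $K^\pm$ so large that these balls cover
\[
H=(M\sm K^+)\cap F(M\sm K^-).
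\]
Now put $U^+=K^+$ and $U^-=\varphi^{-1}(K^-)$.

\emph{Conditions \textup{(S1)} and \textup{(S2)}.} The sets $\varphi(U^+)$ and $U^-$ shrink towards $A^+$ and $A^-$, near which $\tilde\theta$ is the identity. So for large $\tau$ we have $g^{\pm1}=\varphi^{\pm1}$ on $U^\pm$, and
\begin{equation}\label{E: h}
h=F\varphi\ \text{ on }U^+,\qquad h^{-1}=\varphi^{-1}F^{-1}\ \text{ on }M\sm U^+ .
\end{equation}
Condition (S1) follows from the choice of $K^\pm$.

Let $k=\tilde ba^{-1}$. Its isotopy preserves $U^+$ and $U^-$. Since $\tilde a$ commutes with $b$, and $\tilde b_1$ commutes with $e^+$,
\[
kF\varphi k^{-1}=\tilde b\,\theta\,b\tilde a\varphi\,\tilde b^{-1}
=\tilde b\theta\tilde a\varphi=\tilde b_1\tilde\theta\tilde a_1\varphi
=e^+g\,(\varphi^{-1}e^-\varphi).
\]
Hence $khk^{-1}=E^+gE^-$ with $E^\pm\in G(U^\pm)$, and $(E^+)^{-1}k$ satisfies (S2).

\emph{The set $Z$ and condition \textup{(S4)}.} If $z\in Z\cap A^+$ then $h^{-1}(z)=\varphi^{-1}\theta^{-1}f^{-1}(z)\in\Int U^-$. If $z\in Z\cap A^-$ then $h(z)=f(z)\in\Int U^+$. Thus $Z\subset\Omega_h$. It also follows that $p$ and $q$ can share an orbit only if $h(q)=p$, and Lemma~\ref{L: normal}(ii) excludes this. Next, let $B$ be a small fixed closed ball about $f(p)$. On $B$ the map $\varphi$ converges to the constant $p$ in the $C^1$ topology, so $h$ contracts $B$ into its interior. Also $B\subset U^+$ and $g^{-1}(B)\subset U^-$. This proves (S4), and the same reasoning applies to maps close to $h$.

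\emph{The complement of $\Omega_h$.} We show that the points whose orbits miss $U^-$ form a null set; the argument for $U^+$ is the same with time reversed. By \eqref{E: volume}, \eqref{E: h} and Theorem~\ref{T: DO}, the set $\bigcap_jh^j(U^+)$ has dimension less than $d+1\leq n-d$ when $\tau$ is large. By \eqref{E: h}, every other orbit that misses $U^-$ has a backward half-orbit in $H$. It is therefore enough to show that $H_\infty=\bigcap_{i\geq0}h^i(H)$ is null. We may assume that $n$ is even, since otherwise $H$ is empty.

Let $w,w'\in H_\infty$. Suppose that, for each $i$ with $0\leq i\leq j$, the points $w_i=h^{-i}(w)$ and $h^{-i}(w')$ lie in the same one of the balls covering $H$. Let $\delta_i\leq1$ be the distance between them. We have
\[
x(w_{i+1})=\lambda^{-1}x(F^{-1}w_i),\qquad y(F^{-1}w_i)=\lambda^{-1}y(w_{i+1}),
\]
and similarly for $w'$. So there is a fixed constant $L$ such that, with $\epsilon=L/\lambda$,
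\[
\delta_0\leq L|x(w)-x(w')|+\epsilon\delta_1,\qquad
\delta_i\leq\epsilon(\delta_{i-1}+\delta_{i+1})\quad(0<i<j).
\]
For $\epsilon<\frac12$ the maximum principle gives $\delta_i\leq(2\epsilon)^i\delta_0+(2\epsilon)^{j-i}$. Hence $\delta_0\leq2L|x(w)-x(w')|+\rho$, where $\rho=(2\epsilon)^j$. If there are $\nu$ balls, then $H_\infty$ is covered by $O(\nu^j\rho^{-n/2})$ sets of diameter $O(\rho)$. Since $n-d=n/2+1$, the set $H_\infty$ is null once $2\epsilon\nu<1$.
\end{proof}

Only the inclusion $A\subset\Omega_h$ is still missing. Near fixed points of $f$ we cannot perturb $g$ and $h$ independently, so we move $A$ by a perturbation that is supported near $Z$.

\begin{proof}[Proof of Theorem~\ref{T: pair}]
Take $g$ and $h$ from Lemma~\ref{L: model}, and let $C$ be a compact neighbourhood of $Z$ in $\Omega_h\cap\Int U$. If $\alpha\in G(C)$ is close to the identity then $C\subset\Omega_{h\alpha}$. An $h\alpha$-orbit that misses $C$ is an $h$-orbit. Therefore $\Omega_h\subset\Omega_{h\alpha}$.

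The $g$-orbit of a point $w\in A\sm\Omega_h$ is infinite and converges to $Z$ in both directions. So \eqref{E: telescope} applies to a small ball $B$ about $w$, with $g^m(B)$ and $g^{-m-1}(B)$ inside $C$. Letting $\xi$ run through a flow, we obtain a flow in $G(U)$ that moves $w$ in any chosen direction and conjugates $g$ into $gG(C)$. Compose finitely many of these flows. We obtain a family $\eta_\sigma\in G(U)$ such that, for small $\sigma$, we have $\eta_\sigma g\eta_\sigma^{-1}\in gG(C)$, and $\sigma\mapsto\eta_\sigma(w)$ is a submersion for all $w$ near the compact set $A\sm\Omega_h$.

By Lemma~\ref{L: general} there are arbitrarily small $\sigma$ such that $\eta=\eta_\sigma$ maps $A$ into $\Omega_h$. Write $\eta g\eta^{-1}=g\alpha$ and put $h'=\eta^{-1}h\alpha\eta$. Then $h'g^{-1}=\eta^{-1}f\eta$. The pair $(g,h')$ satisfies (S1) and (S4) because $h'$ is close to $h$. It satisfies (S2) with $k\eta$ in place of $k$. It satisfies (S3) because $\Omega_{h'}\supset\eta^{-1}(\Omega_h)$.
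\end{proof}

\section{Proof of Theorem~\ref{T: repair}}\label{S: repair}

Fix a separated pair $(g,h)$. If $khk^{-1}=gE$, then multiplying both maps by $E$ removes the error $E$ but creates a copy of it elsewhere. We shall arrange that repeating this operation carries the error along an infinite chain of disjoint sets, on which it can shed commutators one at a time. The device of distributing commutators among disjoint copies of a set comes from \cite{BIP,Ts08}. Our chain has to be built before $E$ is known, because building it changes $E$.

By (S1) the sets $\Omega_g$ and $\Omega_h$ are open, and $g$ and $h$ generate free and properly discontinuous actions on them. Let $\pi_g:\Omega_g\to X_g$ and $\pi_h:\Omega_h\to X_h$ be the projections to the quotient manifolds. Let $W^\pm=\bigcup_jg^j(U^\pm)$. Note that $\bigcap_jg^j(U^\pm)=A^\pm$ and $A\cap\Omega_g=\emptyset$.

\begin{lemma}\label{L: comparison}
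There is a diffeomorphism $\kappa_0:\Omega_h\to\Omega_g$ with $\kappa_0h=g\kappa_0$ that has the following property. Let $\kappa=\tilde\xi\kappa_0$, where $\tilde\xi$ is the time-one map of the lift of a compactly supported isotopy of $X_g$. Then
\begin{enumerate}
\item[(i)] for each compact $C\subset\Omega_h$ and each neighbourhood $T$ of $A$, there is $k\in G$ such that $k=\kappa$ on $C$ and $khk^{-1}\in gG(T)$;
\item[(ii)] on each compact submanifold of $U^\pm\cap\Omega_h$, the map $\kappa$ is isotopic to the inclusion through embeddings in $W^\pm$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (S2) we have $k_0hk_0^{-1}=gE^+E^-$ with $E^\pm\in G(U^\pm)$. Define $k_{j+1}=(g^{j+1}_*E^+)^{-1}(g^{-j}_*E^-)k_j$. Then
\[
k_jhk_j^{-1}=g\,(g^j_*E^+)(g^{-j}_*E^-),
\]
and $k_j$ is isotopic to the identity through maps preserving $U^\pm$. It follows that $k_j$ maps $h^{\pm j}(U^\pm)$ onto $g^{\pm j}(U^\pm)$, and that every $k_i$ with $i\geq j$ agrees with $k_j$ outside $h^j(U^+)\cup h^{-j}(U^-)$. So the $k_j$ stabilise on compact subsets of $\Omega_h$, and their inverses stabilise on compact subsets of $\Omega_g$. The limit $\kappa_0$ conjugates $h$ to $g$, respects $U^\pm$, and satisfies (i) and (ii).

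Property (ii) passes to $\tilde\xi\kappa_0$ because $\Omega_g\subset W^\pm$. For (i), by fragmentation it suffices to pass from $\kappa$ to $\tilde\xi\kappa$ when $\tilde\xi=\prod_{j\in\mathbb{Z}}g^j_*\xi$ and $\xi$ is supported in a small ball in $\Omega_g$. For large $m$, the map $\eta$ of \eqref{E: telescope} agrees with $\tilde\xi$ on $\kappa(C)$ and conjugates $g$ into $gG(T)$. Apply (i) to $\kappa$, using a neighbourhood of $A$ in $T$ that misses the support of $\eta$, to obtain $k$. Then $\eta k$ serves for $\tilde\xi\kappa$.
\end{proof}

We call these maps $\kappa$ \emph{comparison maps}. We now adjust $\kappa$ three times. The first adjustment provides a place where a commutator can be discarded.

\begin{lemma}\label{L: balls}
There are closed balls $O$ and $O'$, a diffeomorphism $\iota:O\to O'$, a comparison map $\kappa$, and integers $m_0,m_1,m_2$ such that
\begin{enumerate}
\item[(i)] $\pi_h$ embeds $O$, $g(O)$, $g^2(O)$ and $O'$ disjointly in $X_h\sm\pi_h(A)$, and $\pi_g$ embeds $O'$, $h(O')$, $h^2(O')$ and $O$ disjointly in $X_g$;
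\item[(ii)] $g^j(O)\to p$ and $g^{-j}(O)\to q$ as $j\to+\infty$;
\item[(iii)] $\kappa g^l=g^{m_l}h^{2-l}\iota$ on $O$, for $l=0,1,2$.
\end{enumerate}
\end{lemma}
\begin{proof}
A generic $g$-orbit in $\Omega_g$ runs from $q$ to $p$ and misses the thin set $\bigcup_jh^j(A)$. Since $p\in\Omega_h$, the map $\pi_h$ is injective near $p$. Choose $z$ so far along such an orbit that $z$, $g(z)$ and $g^2(z)$ lie on distinct $h$-orbits in $\Omega_h$. Similarly, for a generic point $z'\in\Omega_h$ near the attracting fixed point in (S4), the points $z'$, $h(z')$ and $h^2(z')$ lie on distinct $g$-orbits in $\Omega_g$, and the $h$-orbit of $z'$ misses both $A$ and the $g$-orbit of $z$. Small balls $O$ and $O'$ about $z$ and $z'$ satisfy (i) and (ii).

Statement (iii) prescribes the map $X_h\to X_g$ induced by $\kappa$ on three disjoint balls. By (S3), the manifold $X_g\cong X_h$ is connected, and it is non-orientable if $M$ is. If $M$ is orientable then $g$, $h$ and $\kappa_0$ preserve orientation, and we choose $\iota$ to do so too. In either case the disc theorem gives (iii).
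\end{proof}

For $N\subset U$ put $N^\pm=N\cap U^\pm$. If $\psi$ is defined on $N$, then $g^{\pm r}\psi$ denotes the map equal to $g^r\psi$ on $N^+$ and to $g^{-r}\psi$ on $N^-$. A \emph{standard neighbourhood} of $A$ is a subset of $\Int U$ of the form
\[
\varphi_t\{\ell\leq d+\tfrac14\}\cup\varphi_{-t}\{\ell\geq n-d-\tfrac14\}.
\]

The map $\pi_h$ need not be injective on $A$, because $g$ and $h$ may agree on part of $A$. The second adjustment separates the points of $A$ from one another, one disc at a time.

\begin{lemma}\label{L: chain}
The map $\kappa$ of Lemma~\ref{L: balls} can be chosen so that there are a standard neighbourhood $N$ and embeddings $\psi_0,\dots,\psi_s:N\to\Omega_h$, with $\psi_l(N^\pm)\subset U^\pm$, such that
\begin{enumerate}
\item[(i)] $\psi_0$ is the inclusion, and $\psi_{l+1}=g^{\pm r_l}\kappa\psi_l$ for some positive integers $r_0,\dots,r_{s-1}$;
\item[(ii)] the sets $\pi_h\psi_l(N)$ are disjoint from each other and from the set $B=\pi_h(O\cup g(O)\cup g^2(O)\cup O')$;
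\item[(iii)] $\pi_h\psi_s$ is injective;
\item[(iv)] $N^\pm$ is covered by the sets $\psi_l^{-1}(g^e(\Int O))$ with $1\leq l\leq s$ and $\pm e>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N_0\subset U\cap\Omega_h$ be an open neighbourhood of $A$ such that $\pi_h(N_0)$ misses $B$. By (S4), $\pi_h$ is injective on an open neighbourhood $V$ of $\{p,q\}$. Write $A$ as the union of a sequence $\Delta_0,\Delta_1,\dots$ of smoothly embedded closed discs, on each of which $\pi_h$ is injective.

We define the $\psi_i$ near $A$ by induction. Put $Y_i=\psi_i(A)$ and
\[
R_i=\{(w,w')\in A\times A:\ \psi_i(w')=h^j\psi_i(w)\text{ for some }j\neq0\}.
\]
Only finitely many $j$ can occur, so $R_i$ is compact. Suppose that $\psi_0,\dots,\psi_i$ satisfy (i), that $Y_0,\dots,Y_i$ lie in $N_0$ and have disjoint projections to $X_h$, and that $R_i\subset R_0$.

Remove $B\cup\pi_h(Y_0\cup\dots\cup Y_{i-1})$ from $X_h$, and let $X'\subset X_g$ correspond to the remainder under $\kappa$. We have removed four disjoint balls and a compact thin set, so $X'$ is open and connected. Changing $\kappa$ by an isotopy compactly supported in $X'$ affects neither Lemma~\ref{L: balls}(iii) nor the germs of $\psi_0,\dots,\psi_i$ along $A$.

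We may assume that $X'$ meets $\pi_g(\Int O)$. Indeed, by Lemma~\ref{L: balls} the images of the first three balls of $B$ miss $\pi_g(O)$. The image of the fourth, on which $\kappa$ is not prescribed, can be moved off $\pi_g(O)$ before the induction starts.

Now $\pi_g\kappa\psi_i(\Delta_i)$ is an embedded disc in $X'$. Change $\kappa$ by an isotopy of $X'$ that moves this disc into $\pi_g(\Int O)$. Define $\psi_{i+1}=g^{\pm r_i}\kappa\psi_i$, with $r_i$ so large that
\begin{itemize}
\item $\psi_{i+1}(A^\pm)\subset N_0^\pm$;
\item $\psi_{i+1}(\Delta_i)\subset g^e(\Int O)$, where $\pm e>0$ if $\Delta_i\subset A^\pm$;
\item $Y_{i+1}\cap\bigcup_jg^j(O)\subset V$.
\end{itemize}
The last condition can be met by Lemma~\ref{L: balls}(ii), because $\kappa(Y_i)$ meets only finitely many of the sets $g^j(O)$. All three conditions are open.

Next, change $\kappa$ by a generic small isotopy of $X'$, and redefine $\psi_{i+1}$ by the same formula. Points on different $g$-orbits move independently. So, by Lemma~\ref{L: general}, the set $Y_{i+1}$ misses the $h$-orbits of $Y_0,\dots,Y_i$, and two of its points share an $h$-orbit only if they share a $g$-orbit. But $\psi_{i+1}(w)$ and $\psi_{i+1}(w')$ share a $g$-orbit exactly when $\psi_i(w)$ and $\psi_i(w')$ share an $h$-orbit. Therefore $R_{i+1}\subset R_i$, and the induction continues.

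Suppose that $(w,w')\in R_{i+1}$ and $w\in\Delta_i$. Then $\psi_{i+1}(w)$ and $\psi_{i+1}(w')$ are distinct points of a $g$-orbit through $O$. Both lie in $V$, contrary to the injectivity of $\pi_h$ there. Hence the decreasing compact sets $R_i$ have empty intersection, and $R_s=\emptyset$ for all large $s$. By compactness, the open sets in (iv) also cover $A$ for all large $s$. Stop the induction at such an $s$. Then (i)--(iv) hold on every sufficiently small standard neighbourhood $N$.
\end{proof}

The third adjustment leads the chain back into $N$, so that it can be continued indefinitely.

\begin{lemma}\label{L: loop}
We can further arrange that there are a standard neighbourhood $N_1\subset\Int N$ and a positive integer $r_s$ such that $J=g^{\pm r_s}\kappa\psi_s$ maps $N_1^\pm$ into itself, and
\begin{enumerate}
\item[(i)] the iterates $J^j$, for $j\geq0$, are equicontinuous on $N_1$;
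\item[(ii)] for $0\leq l\leq s$, the map $\pi_h\psi_l$ is injective on $S=J(N_1)$, and $\pi_h\psi_l(S)$ misses $\pi_h\psi_l(A)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose standard neighbourhoods $N_1\subset\Int N$ and $N_2\subset\Int N_1$. The map $g^{\pm r}$ preserves $W^\pm$, and on a standard neighbourhood the flow joins it to the inclusion within that neighbourhood. By Lemma~\ref{L: comparison}(ii) and induction on $l$, the restriction of $\kappa\psi_l$ to $N^\pm$ is therefore isotopic to the inclusion in $W^\pm$. Apply $g^{\pm r_s}$ to this isotopy for $l=s$. If $r_s$ is large, we find that the restriction of $\Psi=g^{\pm r_s}\kappa\psi_s$ to $N_2$ is isotopic to the inclusion within $\Int N_1$. It thus extends to some $\hat\Psi\in G(N_1)$.

By Lemma~\ref{L: general}, for generic $\eta\in G(N_2)$ statement (ii) holds with $\Psi\eta(A)$ in place of $S$. It then holds for $\Psi\eta(N_3)$, where $N_3\subset N_2$ is a sufficiently small standard neighbourhood.

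The flow identifies $N\sm A$ with $\partial N\times[0,\infty)$, where $\partial N_1$ and $\partial N_3$ lie at levels $t_1<t_3$. Let $c\in G(N)$ act on the second coordinate alone. We require it to increase each point of $(t_1/2,t_3+1)$, to fix all other points, and to take $t_1$ beyond $t_3$. Then $c(N_1)\subset N_3$. The iterates of $c$ converge uniformly on $N_1$, so they are equicontinuous there. Put $\mu=\hat\Psi\eta\in G(N_1)$ and $\gamma=\eta c\mu^{-1}\in G(N)$. Then
\[
\Psi\gamma=\mu c\mu^{-1}\ \text{ on }N_1,\qquad\Psi\gamma(N_1)\subset\Psi\eta(N_3).
\]
Since $\pi_h\psi_s$ is injective, $(\psi_s)_*\gamma$ and its isotopy extend $h$-equivariantly to $\Omega_h$. Precompose $\kappa$ with this extension. The result is a comparison map for which $J=\Psi\gamma$. By Lemma~\ref{L: chain}(ii), none of the earlier conclusions is affected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: repair}]
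Extend the sequence of embeddings on $N_1$ by setting $\psi_{j(s+1)+l}=\psi_lJ^j$, for $j\geq0$ and $0\leq l\leq s$, and extend the $r_i$ periodically. Then $\psi_{i+1}=g^{\pm r_i}\kappa\psi_i$ for all $i\geq0$.

Fix a finite subcover in Lemma~\ref{L: chain}(iv). Let $r\geq2$ bound the integers $|e|$ that occur in it, together with all $r_l$ and $|m_l|$. Put
\[
C=O\cup g(O)\cup g^2(O)\cup\bigcup_{l=0}^s\psi_l(N),\qquad
C'=\bigcup_{|j|\leq r}g^j(\kappa(C)\cup O).
\]
The set $C'$ is compact and misses $A$. Choose an open neighbourhood $T\subset N_1$ of $A$ that misses $C'$, such that $\pi_h\psi_l(T)$ misses $\pi_h\psi_l(S)$ for each $l\leq s$. Lemma~\ref{L: comparison} gives $k\in G$ such that
\[
k=\kappa\ \text{ on }C,\qquad khk^{-1}=gE,\qquad E\in G(T).
\]

Put $T_i=\psi_i(T)$. Since $T$ misses $S$ and $J$ is injective, the sets $J^j(T)$ are pairwise disjoint. By Lemmas~\ref{L: chain} and~\ref{L: loop}, the sets $\pi_h(T_i)$ are disjoint from each other and from $B$, and $\pi_h$ is injective on $T_i$ for $i\geq s$. Applying $\kappa$, we obtain the following.
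\begin{enumerate}
\item[($*$)] The sets $\pi_g(T_i)$, for $i\geq1$, are disjoint from each other and from $\pi_g(O'\cup h(O')\cup h^2(O'))$. For $i>s$, the map $\pi_g$ is injective on $T_i$.
\end{enumerate}

By Theorem~\ref{T: perfect}, $E$ is a product of commutators $c_1,\dots,c_m$, where $c_j$ is a commutator in $G(V_j)$ and $V_j$ is an open subset of $T^+$ or $T^-$ of arbitrarily small diameter. Number the factors in $T^+$ from right to left, and those in $T^-$ from left to right. By equicontinuity, the diameters can be taken so small that each $J^j(V_j)$ lies in a member of our finite subcover. So there are indices $s<i_1<\dots<i_m$ and integers $e_j$ such that
\[
\psi_{i_j}(V_j)\subset g^{e_j}(\Int O),\qquad 0<\pm e_j\leq r\ \text{ if }V_j\subset T^\pm .
\]
Let $E_i$ be the product that remains when the factors $c_j$ with $i_j\leq i$ are deleted from $E$. Put $\alpha_i=(\psi_i)_*E_i$. Then $\alpha_0=E$, and $\alpha_i$ is the identity for $i\geq i_m$.

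By ($*$), the subsets $g^{-e_j}\psi_{i_j}(V_j)$ of $O$ are pairwise disjoint. Therefore
\[
c=\prod_{j=1}^m(g^{-e_j}\psi_{i_j})_*c_j
\]
is a single commutator in $G(O)$, say $c=x_1^{-1}x_0^{-1}x_1x_0$. With $x_2=(x_0x_1)^{-1}$ we have
\begin{equation}\label{E: order}
x_0x_1x_2=1,\qquad x_2x_1x_0=c .
\end{equation}
Define
\[
\beta=\prod_{l=0}^2g^l_*x_l,\qquad
\beta'=\prod_{l=0}^2(h^{2-l}\iota)_*x_l,\qquad
\alpha=\beta\beta'\prod_{i\geq0}\alpha_i .
\]
In each of these products the factors have disjoint supports. We show that $h\alpha\sim g\alpha$ by repeated use of \eqref{E: slide}.

In $h\alpha$, slide the factor $\iota_*x_2$ one step forwards under $h$. It joins $(h\iota)_*x_1$ to form $(h\iota)_*(x_1x_2)$. Slide this one step further to obtain $(h^2\iota)_*(x_0x_1x_2)$, which is the identity by \eqref{E: order}. Thus $\beta'$ can be omitted. Conjugating by $k$ gives
\[
h\alpha\sim gE\,(\kappa_*\beta)\prod_{i\geq0}\kappa_*\alpha_i .
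\]

The remaining slides are under $g$. They take place within $C'$, so they never meet the support of $E$. By ($*$), the displayed factors after $E$ are supported on disjoint sets of $g$-orbits, so they can be treated separately.

By Lemma~\ref{L: balls}, the three factors of $\kappa_*\beta$ slide to the three factors of $\beta'$. Next, slide the part of $\kappa_*\alpha_i$ in $\kappa(T_i^+)$ forwards by $r_i$ steps, and slide the part in $\kappa(T_i^-)$ backwards by $r_i$ steps. These two parts never meet, because an $h$-orbit cannot visit $U^-$ after it has visited $U^+$. We obtain
\[
h\alpha\sim gE\,\beta'\prod_{i\geq1}(\psi_i)_*E_{i-1} .
\]

The factor $(\psi_i)_*E_{i-1}$ equals $\alpha_i$ unless $i=i_j$ for some $j$. In that case it is $\alpha_i\,(\psi_i)_*c_j$ if $e_j>0$, and it is $((\psi_i)_*c_j)\,\alpha_i$ if $e_j<0$. Either way, \eqref{E: slide} allows $(\psi_i)_*c_j$ to slide to $O$, and by ($*$) it meets no other factor once it has left $T_i$. Hence
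\[
h\alpha\sim gE\,\beta'\,c\prod_{i\geq1}\alpha_i .
\]
Finally, write $c=x_2x_1x_0$. Slide $x_2x_1$ one step forwards, and then slide $g_*x_2$ one step further. This turns $c$ into $\beta$. Since $E=\alpha_0$, the resulting map is $g\alpha$.
\end{proof}

\section{Proof of Theorem~\ref{T: main}}\label{S: main}

\begin{proof}[Proof of Theorem~\ref{T: main}]
The identity is a commutator, and so is every conjugate of a commutator. By Theorem~\ref{T: pair}, it therefore suffices to consider $f=hg^{-1}$, where $(g,h)$ is a separated pair. Theorem~\ref{T: repair} gives $\alpha$ and $k$ in $G$ such that $h\alpha=k(g\alpha)k^{-1}$. Then
\[
f=(h\alpha)(g\alpha)^{-1}=k(g\alpha)k^{-1}(g\alpha)^{-1}.\qedhere
\]
\end{proof}

In geometric terms, every element of $G$ is the boundary holonomy of a flat $M$-bundle over a torus with one hole. The theorem extends at once to disconnected closed manifolds, for which $G$ is the product of the groups of the components. The proof does not cover the circle or the $2$-sphere, because it repeatedly uses the fact that arcs can be moved off sets of codimension $d+1$.

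\end{document}
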